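\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Soliton resolution for the massive Thirring model with arbitrary data of finite charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove soliton resolution for every $L^2$ solution of the massive Thirring model in one dimension. No smallness, smoothness, decay or spectral assumption is made. Thus infinitely many solitons, multiple eigenvalues, spectral singularities and algebraic solitons are all allowed. The solution splits into multi-solitons whose parameters are determined by the data, and radiation whose local charge tends to zero uniformly in space. The limiting distributions of the radiation in frequency and in velocity are identified.
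\end{abstract}

\section{Introduction}

The subject of this paper is the massive Thirring model \cite{Th}
\begin{equation}\label{mtm}
\left\{\begin{array}{l} i(u_t+u_x)+v+|v|^2u=0,\\ i(v_t-v_x)+u+|u|^2v=0,\end{array}\right.
\end{equation}
for $\psi=(u,v):\R^2\to\C^2$, where
\begin{equation}\label{data}
\psi|_{t=0}=\psi_0\in L^2(\R;\C^2).
\end{equation}
Any nonzero values of the mass and of the coupling constant reduce to (\ref{mtm}) by scaling, the change $v\mapsto -v$ and complex conjugation. We write
\[ Q(f)=\|f\|_{L^2}^2,\qquad \|f\|_*=\sup_{y\in\R}\|f\|_{L^2(y,y+1)} .\]
Candy \cite{Ca} proved that (\ref{mtm})--(\ref{data}) has a global solution $\psi\in C(\R;L^2)$ which conserves the charge $Q$ and any $H^s$ regularity of the data, and that $\psi_0\mapsto\psi$ is continuous from $L^2$ to $C([-T,T];L^2)$ for each $T$. This is the solution meant below. It is a limit of classical solutions with $C_c^\infty$ data.

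When the mass is absent, the charge escapes along the characteristics. Huh \cite{Hu} described the asymptotics of the massless Thirring model. Zhang \cite{Zh} treated a class of massless equations containing the Thirring and Gross--Neveu models, and showed that for bounded data of small charge the charge in each bounded interval tends to zero. With a mass this fails, because there are solitons. The expected substitute is the soliton resolution conjecture: every solution should split into solitons and a part that disperses.

For (\ref{mtm}) this has been known only for restricted data. Candy and Lindblad \cite{CL} obtained modified scattering for small, smooth, decaying data. Orbital stability of single solitons was studied in \cite{PS,CPS}. The closest results are those of Saalmann \cite{Sa} and of He, Liu and Qu \cite{HLQ}, who use the Lax pair of \cite{KM,KN} and nonlinear steepest descent. In \cite{HLQ} the resolution, with precise asymptotics of the radiation, is proved when $(1+|x|)\partial_x^j\psi_0\in L^2$ for $j\le2$ and the spectrum is generic; only finitely many, exponentially localized, solitons occur. The model also has algebraic solitons, which decay like $1/|x|$ and correspond to eigenvalues embedded in the continuous spectrum. Their interactions have been studied through exact solutions \cite{HHP,LPT,ZHFP}. For resolution theorems obtained without steepest descent for other equations, see \cite{Ec,GGM}.

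Here we treat all data in the charge class, which is the critical space for (\ref{mtm}). To state the results, let $\lambda\ne0$, $z=\lambda^2$, $k=(z-z^{-1})/4$, and let $\sigma_2,\sigma_3$ be the Pauli matrices. The Lax matrix of $f=(u,v)$ is
\begin{equation}\label{lax}
L_f=-i(k+V)\sigma_3+\begin{pmatrix}0&p\\ q&0\end{pmatrix},
\end{equation}
where
\[ V=\tfrac14(|u|^2-|v|^2),\qquad p=-\tfrac i2(\lambda v-\lambda^{-1}u),\qquad q=-\tfrac i2(\lambda\bar v-\lambda^{-1}\bar u).\]
Put
\[ X=\{z\neq0:\ 0\le\arg z\le\pi\},\qquad Y=\{z\in X:\ \arg z>0\},\qquad c(z)=\frac{1-|z|^2}{1+|z|^2}.\]
The soliton with parameter $z=re^{i\gamma}\in Y$ has charge $4\gamma$, velocity $c(z)$ and shape
\begin{equation}\label{sol}
S_z(x)=e^{-\frac i2(r-r^{-1})x\cos\gamma}\Big(-r^{-1/2}\,\overline{U_\gamma(y)},\ r^{1/2}U_\gamma(y)\Big),\qquad y=\tfrac12(r+r^{-1})x .
\end{equation}
Here $U_\gamma(y)=\sin\gamma/\cosh(y\sin\gamma+i\gamma/2)$ for $\gamma<\pi$, and $U_\pi(y)=2/(1+2iy)$ gives the algebraic soliton. Multi-solitons are the Darboux transforms of the zero solution (see \cite{De}). We always write $\gamma_j=\arg z_j$.

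\begin{definition}\label{def}
Let $z_1,\dots,z_n\in Y$. A function $S\in L^2$ is an $n$-soliton with these parameters if $Q(S)=4\sum\gamma_j$ and there is a $2\times 2$ matrix $D=\sum_{|m|\le n}D_m(x)\lambda^m$ such that $D_x=L_SD-DL_0$ and
\begin{equation}\label{dar}
\det D=\prod_{j=1}^n\frac{(z-z_j)(z-\bar z_j)}{z},\quad D(-\lambda)=(-1)^n\sigma_3D(\lambda)\sigma_3,\quad \overline{D(\bar\lambda)}=\sigma_2D(\lambda)\sigma_2 .
\end{equation}
For an infinite family $(z_j)$, an $\infty$-soliton is a function of charge $4\sum\gamma_j$ which is an $L^2$ limit of $n$-solitons with parameters taken from the family. All these functions are called multi-solitons.
\end{definition}

The $1$-solitons are translates and phase rotations of (\ref{sol}); see Lemma \ref{one}. To describe the radiation we use the self-adjoint operator
\[ Z=\begin{pmatrix}0&-1\\-1&2i\partial_x\end{pmatrix}.\]
It acts as $i(\partial_t+\partial_x)$ on solutions of the linear Dirac equation, and $c(Z)$ is the group velocity. Let $\s_f$ be the spectral measure of $f$ for $Z$, so that $\int F\,d\s_f=\langle F(Z)f,f\rangle$. It is a measure on $\R\setminus\{0\}$ of mass $Q(f)$. Convergence of measures is called narrow when it is tested on bounded continuous functions, and vague when it is tested on continuous functions of compact support.

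\begin{theorem}\label{T1}
Let $\psi_0\in L^2$. There are an at most countable family $(z_j)_{j\in J}$ in $Y$ and a positive measure $\nu$ on $\R\setminus\{0\}$, with
\[ Q(\psi_0)=4\sum_{j\in J}\gamma_j+\nu(\R),\]
such that every sequence $t_n\to+\infty$ has a subsequence along which
\[ \psi(x,t_n)=\sum_{l=1}^{N_n}S^l(x-x_n^l)+\rho_n(x)\]
with the following properties.
\begin{description}
\item[(i)] $J$ is partitioned into nonempty classes $J_l$, and $S^l$ is a multi-soliton with parameters $(z_j)_{j\in J_l}$. No nonreal parameter is repeated within a class. The integers $N_n$ tend to the number of classes, which may be $0$ or $\infty$.
\item[(ii)] $|x_n^l-x_n^{l'}|\to\infty$ for $l\ne l'$, and $x^l_n/t_n\to c(z_j)$ for every $j\in J_l$.
\item[(iii)] $\|\rho_n\|_*\to0$, $\s_{\rho_n}\to\nu$ narrowly, and for every bounded continuous $\varphi$,
\[ \big\|\big(\varphi(x/t_n)-\varphi(c(Z))\big)\rho_n\big\|_{L^2}\to0 .\]
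\end{description}
\end{theorem}

By (ii), only solitons of the same velocity can stay together. Such bound states cannot be omitted, since breathers are exact solutions. When the spectrum does not permit them, no subsequence is needed.

\begin{theorem}\label{T2}
Suppose that $|z_j|=|z_{j'}|$ with $j\ne j'$ occurs only when $z_j=z_{j'}\notin\R$. Then there are real functions $x_j(t)$, $\alpha_j(t)$ and integers $N(t)\to\#J$ such that
\[ \psi(x,t)=\sum_{j=1}^{N(t)}e^{i\alpha_j(t)}S_{z_j}(x-x_j(t))+\rho(x,t),\]
where, as $t\to+\infty$, we have $x_j(t)/t\to c(z_j)$, $|x_j(t)-x_{j'}(t)|\to\infty$ for $j\ne j'$, and $\rho(t)$ satisfies {\rm (iii)}.
\end{theorem}

The last theorem is the massive counterpart of the decay result in \cite{Zh}.

\begin{theorem}\label{T3}
For every $\psi_0\in L^2$ and every bounded continuous $\varphi$,
\[ \lim_{t\to+\infty}\int\varphi(x/t)|\psi(x,t)|^2dx=4\sum_{j\in J}\gamma_j\varphi(c(z_j))+\int\varphi(c(s))\,d\nu(s).\]
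If no $z_j$ has modulus $1$, then $\int_a^b|\psi(x,t)|^2dx\to0$ for all $a<b$. Moreover, $\|\psi(t)\|_*\to0$ if and only if $J$ is empty.
\end{theorem}

\begin{remark}
The $z_j$ and $\nu$ are the spectral data of $\psi_0$ constructed in Proposition \ref{spec}. The nonreal $z_j$ are the eigenvalues of the Lax problem, and the negative ones give the algebraic solitons. We claim no rate of convergence and do not determine the phase of the radiation. When velocities coincide, the partition in Theorem \ref{T1} is allowed to depend on the subsequence.
\end{remark}

The proof uses no Riemann--Hilbert problem. We write the charge as the total mass of a conserved measure on $X$ which also records the algebraic solitons. We then show that the part of this measure with $c(z)<c$ ends up to the left of the line $x=ct$. Consequently the measure of any local limit of the solution lives on one semicircle. A Wronskian identity in $z$ excludes radiation concentrated at its positive endpoint, and Darboux transformations identify the limit.

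Several ideas come from earlier work. Trace formulas for the charge, the factorization of the transmission coefficient along separating profiles, and their use for large data compactness were developed for the derivative Schr\"odinger equation in \cite{BP,HKV}. That limit points should be reflectionless is the theme of \cite{Re}. The Wronskian argument is modelled on the proof of the polynomial $abc$ theorem \cite{Ma}. Integrals of the charge along characteristics are used as in \cite{Zh}.

Section 2 constructs the spectral measure. Section 3 identifies the functions that carry no radiation. Section 4 follows the measure along the flow, and Section 5 derives the three theorems.

\section{Spectral distribution of the charge}

We write $z=re^{i\theta}$, $\C^*=\C\setminus\{0\}$, and $\R_\pm$ for the open half-lines. For $z$ in the upper half-plane $\C_+$ we take $\lambda$ in the first quadrant. With $\kappa=(r+r^{-1})/2\ge1$,
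\begin{equation}\label{pq}
2\Im k=\kappa\sin\theta,\qquad |p|,|q|\le(\kappa/2)^{1/2}|f| .
\end{equation}
The matrix $L=L_f$ satisfies $L(-\lambda)=\sigma_3L(\lambda)\sigma_3$ and $\overline{L(\bar\lambda)}=\sigma_2L(\lambda)\sigma_2$. It lies in $su(2)$ for $z>0$ and in $su(1,1)$ for $z<0$.

Let $f\in L^2$ and $z\in\C_+$. The Jost solutions are the bounded solutions of
\[ \mu_1'=(L+ik)\mu_1,\quad \mu_1(-\infty)=e_1,\qquad \mu_2'=(L-ik)\mu_2,\quad\mu_2(+\infty)=e_2 .\]
To construct $\mu_1$, put $\omega(x)=\int_{-\infty}^xV$ and $\tilde f=e^{2i\omega}f$, and let $\tilde p,\tilde q$ correspond to $\tilde f$. Then $\mu_1=e^{-i\omega\sigma_3}(A,B)^T$, where
\begin{equation}\label{volt}
A=1+\int_{-\infty}^x\tilde pB,\qquad B=\K(\tilde qA),\qquad \K g(x)=\int_{-\infty}^xe^{2ik(x-y)}g(y)\,dy .
\end{equation}
By (\ref{pq}) and Young's inequality the Volterra series converges, and $|A|\le e^{Q(f)/(2\sin\theta)}$. The construction of $\mu_2$ is symmetric. Hence
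\[ M=(\mu_1,\mu_2)=\begin{pmatrix}a_-&b_+\\ b_-&a_+\end{pmatrix}\]
is analytic in $z$ and continuous in $f$. For bounded $Q(f)$ and $z$ in a compact subset of $\C_+$, it is uniformly bounded and
\begin{equation}\label{bsmall}
|b_\pm(x)|\le C\int e^{-2\Im k\,|x-y|}|f(y)|\,dy .
\end{equation}
The determinant of two solutions of $\mu'=(L+ik)\mu$ is a multiple of $e^{2ikx}$. So a solution bounded at $-\infty$ is a multiple of $\mu_1$, and likewise for $\mu_2$ at $+\infty$. The function
\[ a_f=\det M=a_-a_+-b_-b_+\]
is independent of $x$ and equals $a_-(+\infty)$ and $a_+(-\infty)$. Thus $a_-(x)$ and $a_+(x)$ are the functions $a$ of the restrictions of $f$ to $(-\infty,x)$ and $(x,\infty)$.

If $f$ has compact support, then $M$ is analytic in $\lambda\in\C^*$ and $a_\pm,a_f$ are analytic in $z\in\C^*$. Also $|a_\pm|^2+|b_\pm|^2=1$ on $\R_+$ and $|a_\pm|^2-|b_\pm|^2=1$ on $\R_-$. In particular, with $w_\pm=b_\pm/a_\pm$,
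\begin{equation}\label{neg}
a_f=a_-a_+(1-w_-w_+),\qquad |w_\pm|^2=1-|a_\pm|^{-2}<1\qquad\text{on }\R_- .
\end{equation}

\begin{lemma}\label{small}
Let $\eps_0=1/12$. If $\|f\|_*\le\eps_0\sin\theta$, then $a_f(z)\ne0$ and
\[ \Big|\log a_f(z)-\frac i4\int\frac{s+z}{s-z}\,d\s_{\tilde f}(s)\Big|\le\frac{C\|f\|_*^2\,Q(f)}{\sin^3\theta}.\]
The branch of the logarithm is continuous in $(f,z)$ and vanishes for $f=0$.
\end{lemma}
{\it Proof.} Cutting the line into intervals of length $1/\kappa$ gives
\[ \eta:=\sup_x\int_{-\infty}^xe^{-2\Im k\,(x-y)}(|p|+|q|)\,dy\le\frac{3\|f\|_*}{\sin\theta}\le\frac14 .\]
As long as $A\ne0$, the quotient $w=B/A$ satisfies $w=\K(\tilde q-\tilde pw^2)$ and $A=\exp\int_{-\infty}^x\tilde pw$. A continuity argument shows that $|w|\le\eta$ and $A\ne0$ on $\R$. Therefore
\[ \log a_f=-i\int V+\int\tilde p\,\K\tilde q-\int\tilde p\,\K(\tilde pw^2),\]
and the last term is at most $\eta^2Q(f)/(2\sin\theta)$ in modulus. In the Fourier variable $\xi$ the symbol of $(Z+z)(Z-z)^{-1}$ is
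\[ -\sigma_3-\frac1{2k+\xi}\begin{pmatrix}z^{-1}&-1\\-1&z\end{pmatrix}.\]
Plancherel's theorem then gives, for every $f\in L^2$,
\begin{equation}\label{quad}
\frac i4\int\frac{s+z}{s-z}\,d\s_f(s)=-i\int V+\int p\,\K q .
\end{equation}
It remains to apply (\ref{quad}) to $\tilde f$. $\Box$

\medskip
Let $\mathcal A$ be the class of functions analytic in $\C^*$ with no zero on $\R_-$. For $g\in\mathcal A$, let $\n[g]$ be the counting measure of its zeros in $\C_+$, with multiplicity. Define a signed measure on $X$ by
\[ \m[g]=4\theta\,\n[g]-\frac2\pi\log|g(s)|\,\frac{ds}{s},\]
the second term being carried by the real line. Both measures are additive under products. A \emph{test function} is a real $\chi\in C_c^\infty(\C^*)$ with $\chi(\bar z)=\chi(z)$. Green's formula and the Cauchy--Riemann equations give
\begin{align}
\int\chi\,d\m[g]&=\frac2\pi\iint_{\C_+}\log|g|\,\Delta(\theta\chi)+2\int_{-\infty}^0\chi\,d\arg g,\label{G1}\\
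2\pi\int\chi\,d\n[g]&=\iint_{\C_+}\log|g|\,\Delta\chi+\int_{-\infty}^0\chi\,d\arg g.\label{G2}
\end{align}
In (\ref{G2}), and whenever $\n$ is tested, $\chi$ is assumed to vanish near $\R_+$. Accordingly, vague convergence always refers to $X$ for the measures $\m$ and to $Y$ for the measures $\n$.

A zero which tends to $\R_-$ carries the mass $4\pi$ and leaves no trace inside $\C_+$. The next lemma keeps track of such zeros.

\begin{lemma}\label{comp}
Let $\Omega=\{z\in\C_+:r_1<|z|<r_2\}$ with $0<r_1<r_2<\infty$, and $\Omega_-=\Omega\cap\{\Re z<0\}$. Let $g_n,h_n\in\mathcal A$ converge locally uniformly in $\Omega$ to the same function, not identically zero. Suppose that $\log|g_n|,\log|h_n|\le H_n$, where the $H_n\ge0$ are harmonic and locally uniformly bounded in $\Omega$. Assume one of the following:
\begin{description}
\item[(1)] $g_n$ and $h_n$ have no zero in $\Omega_-$;
\item[(2)] the number of zeros of $h_n$ in $\Omega_-$ is bounded, and $g_n/h_n$ takes no negative value on $\R_-$.
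\end{description}
Then $\m[g_n]-\m[h_n]$ and $\n[g_n]-\n[h_n]$ tend to zero on test functions supported in $r_1<|z|<r_2$.
\end{lemma}
{\it Proof.} Choose $z_*\in\Omega$ where the limit is not zero, and map $\Omega$ conformally onto the unit disc with $z_*\mapsto0$. The map extends conformally across the two open real segments of $\partial\Omega$. The functions $H_n$ and $H_n-\log|g_n|$ are nonnegative, superharmonic and bounded at $z_*$, so their circular means in the disc are bounded. Hence the integral of $|\log|g_n||$ over $\operatorname{supp}\chi\cap\{0<\Im z<\eps\}$ is $O(\eps)$ uniformly in $n$. The same holds for $h_n$. On compact subsets of $\Omega$ the logarithms converge in $L^1$. Thus
\[ U_n:=\log|g_n/h_n|\to0\quad\text{in }L^1(\Omega\cap\operatorname{supp}\chi).\]
By (\ref{G1}) and (\ref{G2}) it suffices to show that the derivative of $\beta_n=\arg(g_n/h_n)$ tends to zero in distributions on $(-r_2,-r_1)$.

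Consider a small rectangle $I\times[0,y]$, with $I\subset(-r_2,-r_1)$, which contains no zero of $g_nh_n$ for large $n$. We may assume that the limit function has no zero on its top side. There $\beta_n=2\pi j_n+o(1)$ with integers $j_n$. For $\phi\in C_c^\infty(I)$,
\[ \int\phi(s)\big(\beta_n(s+iy)-\beta_n(s)\big)ds=-\iint_{I\times[0,y]}\phi'\,U_n\to0 .\]
So $\beta_n-2\pi j_n\to0$ in distributions on $I$. This settles case (1).

In case (2) we can take $|\beta_n|<\pi$ on $\R_-$. Then (\ref{G2}) with $\chi\ge0$ shows that $g_n$ also has a bounded number of zeros near any compact subinterval. Along a subsequence all these zeros converge, and the rectangle argument applies away from finitely many points. The bound $|\beta_n|<\pi$ forces $j_n=0$ for large $n$. Being bounded, $\beta_n$ tends to zero in distributions on the whole subinterval. Since this applies to every subsequence, the lemma follows. $\Box$

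\medskip
A set in $L^2$ is called equicontinuous if $\|f(\cdot+h)-f\|_{L^2}\to0$ as $h\to0$ uniformly on the set. A bounded equicontinuous set is precompact in $L^2_{loc}$. A family of measures on $X$ is tight if their masses outside $\{R^{-1}\le|z|\le R\}$ tend to zero uniformly as $R\to\infty$.

\begin{proposition}\label{spec}
To each $f\in L^2$ one can assign an at most countable family $(z_j)$ in $Y$ and a positive measure $\nu_f$ on $\R\setminus\{0\}$ so that
\[ \n_f=\sum_j\delta_{z_j},\qquad\m_f=4\sum_j\gamma_j\delta_{z_j}+\nu_f\]
have the following properties.
\begin{description}
\item[(a)] $\m_f(X)=Q(f)$, and in $\C_+$
\begin{equation}\label{rep}
\log|a_f(z)|=\sum_j\log\Big|\frac{z-z_j}{z-\bar z_j}\Big|-\frac12\int\frac{s\Im z}{|s-z|^2}\,d\nu_f(s).
\end{equation}
\item[(b)] For each $x$, the entries of $M(x,z)$ are bounded by $e^{H(z)}$, where $H$ is harmonic in $\C_+$ and $0\le H\le\frac14Q(f)\tan(\theta/2)$.
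\item[(c)] If $\|f\|_*<\eps_0$, then $\gamma_j\le\arcsin(\|f\|_*/\eps_0)$ for all $j$.
\item[(d)] A bounded set in $L^2$ is equicontinuous if and only if its measures $\m_f$ are tight.
\item[(e)] On $L^2$, the map $f\mapsto\m_f$ is narrowly continuous and $f\mapsto\n_f$ is vaguely continuous. If $f$ has compact support, then $\m_f=\m[a_f]$ and $\n_f=\n[a_f]$.
\end{description}
\end{proposition}

Before the proof we note that (\ref{rep}) is stable under vague limits. Suppose that pairs $(\m_n,\n_n)$ of the above form, with $\m_n(X)$ bounded, converge vaguely to $(\m,\n)$. Then $\n$ is a sum of unit masses, $\nu=\m-4\theta\n$ is a positive measure on the real line, and the right side of (\ref{rep}) converges off the support of $\n$. Indeed, the kernel
\[ \frac1{4\arg\zeta}\log\Big|\frac{z-\zeta}{z-\bar\zeta}\Big| \]
is bounded in modulus by $|\zeta|\Im z/(2|z-\zeta|^2)$, which vanishes at $\zeta=0,\infty$, and it tends to $-s\Im z/(2|s-z|^2)$ as $\zeta\to s>0$. Near $\R_+$ we therefore use the convergence of $\m_n$, and elsewhere the separate convergence of $\n_n$ and $\nu_n$. In particular, if (a) holds for a bounded sequence $f_n$, no limit of $a_{f_n}$ vanishes identically.

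\medskip\noindent
{\it Proof.} In Steps 1 and 2, $f$ is a step function with compact support, $Q=Q(f)$, and we put $\m_f=\m[a_f]$, $\n_f=\n[a_f]$. Since $|a_f|\le1$ on $\R_+$ and $|a_f|\ge1$ on $\R_-$, we have $\m_f\ge0$.

{\it Step 1: (a), (b) and (c) for step functions.} On an interval of length $h$ where $f$ is constant, $L^2=-k_1^2I$ with $k_1^2=(k+V)^2-pq$, and
\[ e^{ikh}e^{hL}=\tfrac12e^{i(k-k_1)h}(I+iL/k_1)+\tfrac12e^{i(k+k_1)h}(I-iL/k_1).\]
We can take $k_1=k+\frac14|f|^2+O(r^{-1})$ as $r\to\infty$, and $k_1=k-\frac14|f|^2+O(r)$ as $r\to0$. On $X$ this matrix is therefore bounded, and its off-diagonal entries are $O(\kappa^{-1/2})$. Multiplying such matrices, and arguing in the same way for $\mu_2$, we find that $M$ is bounded on $X$ and that
\begin{equation}\label{ends}
a_f=e^{-iQ/4}+O(r^{-1})\quad(r\to\infty),\qquad a_f=e^{iQ/4}+O(r)\quad(r\to0).
\end{equation}
These estimates are uniform for the functions $\tau f$, $0\le\tau\le1$.

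Let $\Theta_f$ be the continuous argument of $a_f$ on $[-\infty,0]$ with $\Theta_f(-\infty)=-Q/4$. By continuity in $\tau$ we have $\Theta_f(0)=Q/4$. By (\ref{ends}), formula (\ref{G1}) for $g=a_f$ extends to functions $\chi$ which are constant near $0$ and near $\infty$. Taking $\chi=1$ gives $\m_f(X)=Q$. Formula (\ref{rep}) is the Poisson--Jensen formula.

On the real line $|b_\pm|\le\max(1,|a_\pm|)$. So (b) holds with $H$ the Poisson integral of $\log^+|a_-|+\log^+|a_+|$. The bound for $H$ follows from (a) for the two restrictions of $f$, because $|s|\Im z/|s-z|^2\le\frac12\tan(\theta/2)$ for $s<0$.

If $\|f\|_*<\eps_0$, Lemma \ref{small} shows that $a_{\tau f}$ does not vanish on the positive imaginary axis. It does not vanish on $[-\infty,0]$ either. By the argument principle and homotopy in $\tau$, $a_f$ has no zero with $\pi/2\le\theta\le\pi$. Lemma \ref{small} now gives (c).

{\it Step 2: (d) for step functions.} Fix a smooth nondecreasing $\chi_0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $R>0$ and $\Lambda\ge1$ put
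\[ \chi(r)=\chi_0\big(\Lambda^{-1}\log(r/R)\big),\qquad T_f(r)=\int\frac{s^2}{s^2+r^2}\,d\s_{\tilde f}(s).\]
We claim that for every integer $N>Q/\eps_0^2$,
\begin{equation}\label{freq}
\Big|\int\chi(|z|)\,d\m_f-\int_0^\infty T_f(r)\chi'(r)\,dr\Big|\le C\Big(\frac{Q^2}N+\frac{NQ}\Lambda\Big).
\end{equation}
With respect to $d\theta\,dr/r$, the modulus of the $j$th term in (\ref{rep}) has integral $\pi\gamma_j(\pi-\gamma_j)$, and that of the kernel multiplying $d\nu_f$ has integral $\pi^2/4$. Hence
\begin{equation}\label{area}
\iint|\log|a_f||\,d\theta\,\frac{dr}r\le\frac{\pi^2}4Q .
\end{equation}
Since $\Delta(\theta\chi)=\theta\Delta\chi=O(\Lambda^{-2}r^{-2})$, formula (\ref{G1}) yields
\[ \int\chi\,d\m_f=\int_0^\infty\big(2\Theta_f(-r)+Q/2\big)\chi'(r)\,dr+O(Q/\Lambda).\]
So we must estimate
\[ I(f)=\int_0^\infty\big(2\Theta_f(-r)+Q(f)/2-T_f(r)\big)\chi'(r)\,dr .\]
Cut $f$ at a point $y$ into its left and right parts $f^-$ and $f^+$. By (\ref{neg}), on $\R_-$,
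\[ |\Theta_f-\Theta_{f^-}-\Theta_{f^+}|=|\arg(1-w_-w_+)|\le\tfrac\pi2|w_-w_+|\le\tfrac\pi2\log|a_-a_+| .\]
By (a), the integral of the right side with respect to $ds/|s|$ is at most $CQ$. Next, the imaginary part of (\ref{quad}) at $z=ir$ gives
\[ |T_f-T_{f^-}-T_{f^+}|(r)\le\kappa F_-(\kappa)F_+(\kappa),\qquad F_\pm(\kappa)=\int_0^\infty e^{-\kappa x}|f(y\pm x)|\,dx .\]
The right side is at most $Q$, and the Laplace transform is bounded on $L^2(0,\infty)$. Its integral with respect to $dr/r$ is therefore also at most $CQ$. As $\chi'\le C/(\Lambda r)$, we obtain
\[ |I(f)-I(f^-)-I(f^+)|\le CQ/\Lambda .\]

Now cut $f$ into $N$ consecutive pieces $g$ of charge $Q/N$. By (c), $\log a_g$ is analytic for $\pi/2\le\theta\le\pi$, and
\[ \Theta_g(-r)-\Im\log a_g(ir)=\int_{\pi/2}^\pi r\partial_r\log|a_g|\,d\theta .\]
By homotopy, the branch here is that of Lemma \ref{small}. After an integration by parts and (\ref{area}), this difference contributes $O(Q(g)/\Lambda)$ to $I(g)$. Lemma \ref{small} gives $2\Im\log a_g(ir)+Q(g)/2=T_g(r)+O(Q(g)^2)$. Summing over the pieces proves (\ref{freq}).

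On a bounded set, the right side of (\ref{freq}) is made small by choosing first $N$ and then $\Lambda$, independently of $R$. Letting $R\to\infty$ and $R\to0$, we see that the $\m_f$ are tight if and only if the $\s_{\tilde f}$ are. Since $Z-Z^{-1}=2i\partial_x$, the latter means that the $\tilde f$ are equicontinuous. Finally, $|\tilde f|=|f|$, and equicontinuity of either family makes the charge of short intervals uniformly small. The phases $\omega$ are then uniformly equicontinuous, so the other family is equicontinuous too.

{\it Step 3: general $f$.} Let $f_n$ and $f'_n$ be two sequences of compactly supported step functions tending to $f$ in $L^2$. Call an interval $I$ good if the measures $\m$ and $\n$ of $f_n\one_I$ and of $f_n'\one_I$ have differences tending vaguely to zero.

If $I$ is bounded, then $a_{f_n\one_I}\to a_{f\one_I}$ locally uniformly in $\C^*$. By (\ref{G1}) and (\ref{G2}) the measures tend to $\m[a_{f\one_I}]$ and $\n[a_{f\one_I}]$, so $I$ is good. A half-line with $Q(f\one_I)<2\pi$ is good by Lemma \ref{comp}(1), because (a) excludes zeros with $\gamma_j\ge\pi/2$. If $I$ is the union of adjacent good intervals $I_1,I_2$, we apply Lemma \ref{comp}(2) to
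\[ g_n=a_{f_n\one_I}\,a_{f'_n\one_{I_1}}a_{f'_n\one_{I_2}},\qquad h_n=a_{f'_n\one_I}\,a_{f_n\one_{I_1}}a_{f_n\one_{I_2}} .\]
Part (a) bounds the number of zeros, and (b) supplies the majorants. By (\ref{neg}), on $\R_-$ the function $g_n/h_n$ is a quotient of two numbers with positive real part. Thus $I$ is good. It follows that $\R$ is good.

Hence $(\m_{f_n},\n_{f_n})$ has a vague limit $(\m_f,\n_f)$ which depends only on $f$. By Step 2, $\m_{f_n}$ converges narrowly. A diagonal argument gives the continuity in (e). Statements (a) and (c) pass to the limit, and so does (b) by Harnack's theorem. The estimate (\ref{freq}) also passes to the limit and gives (d). $\Box$

\begin{lemma}\label{split}
Let $f_n$ be bounded in $L^2$.
\begin{description}
\item[(a)] Suppose $f_n(\cdot+y_n)\to0$ in $L^2_{loc}$, and let $f_n^\pm$ be the parts of $f_n$ on the two sides of $y_n$. Then $\m_{f_n}-\m_{f_n^-}-\m_{f_n^+}\to0$ vaguely, and likewise for $\n$.
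\item[(b)] Suppose $f_n(\cdot+x_n^l)\to S^l$ in $L^2_{loc}$ for $1\le l\le N$, where $|x_n^l-x_n^{l'}|\to\infty$ for $l\ne l'$. Let $R_n\to\infty$ slowly enough, and let $g_n$ be zero on the intervals $|x-x_n^l|\le R_n$ and equal to $f_n$ elsewhere. Then
\[ \Big\|f_n-\sum_lS^l(\cdot-x_n^l)-g_n\Big\|_{L^2}\to0,\qquad Q(f_n)-Q(g_n)\to\sum_lQ(S^l).\]
Moreover $\m_{f_n}-\m_{g_n}\to\sum_l\m_{S^l}$ vaguely, and likewise for $\n$.
\item[(c)] If $\|f_n\|_*\to0$, then $\m_{f_n}-\s_{f_n}\to0$ vaguely.
\end{description}
\end{lemma}
{\it Proof.} (a) By Proposition \ref{spec}(e) we may assume that each $f_n$ has compact support. By (\ref{bsmall}), $a_{f_n}-a_{f_n^-}a_{f_n^+}\to0$ locally uniformly in $\C_+$. In view of (\ref{neg}), Lemma \ref{comp}(2) applies along any subsequence on which $a_{f_n}$ converges.

(b) Choose $R_n$ so that the intervals $|x-x_n^l|\le2R_n$ are disjoint and $f_n(\cdot+x_n^l)-S^l\to0$ in the norm of $L^2(-2R_n,2R_n)$. The first two assertions follow. For the last, apply (a) to $f_n$ and to $g_n$ at the points $x_n^l\pm R_n$, and use the continuity and translation invariance of $\m$ and $\n$.

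(c) Pass to a subsequence with vague limits $\m$ and $\s$. By Proposition \ref{spec}(c), $\n_{f_n}\to0$. So $\m$ lives on the real line and
\[ \log|a_{f_n}(z)|\to-\frac12\int\frac{s\Im z}{|s-z|^2}\,d\m(s).\]
Since $|\omega_n(x)-\omega_n(y)|\le(1+|x-y|)\|f_n\|_*^2$, we have $\int\tilde p_n\K\tilde q_n-\int p_n\K q_n\to0$. Lemma \ref{small} and (\ref{quad}) then give the same limit with $\s$ in place of $\m$. A measure is determined by its Poisson integral, so $\m=\s$. $\Box$

\section{Functions without radiation}

We first remove one eigenvalue by the classical Darboux transformation (compare \cite{De,CPS}).

\begin{lemma}\label{remove}
Let $f\in L^2$ have compact support, and let $z_0=r_0e^{i\gamma_0}\in\C_+$ be a zero of $a_f$. There are $f^\flat\in L^2$ with compact support and a matrix $D=\sum_{|m|\le1}D_m(x)\lambda^m$, satisfying (\ref{dar}) for the single parameter $z_0$, such that
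\[ D_x=L_{f^\flat}D-DL_f,\qquad\n_{f^\flat}=\n_f-\delta_{z_0},\qquad\nu_{f^\flat}=\nu_f .\]
If $\gamma_0\le1$ and $r_0,r_0^{-1},Q(f)$ are bounded by a given constant, then
\begin{equation}\label{close}
\|f^\flat-f\|_{L^2(-R,R)}\le C_R\gamma_0\qquad\text{for all }R>0 .
\end{equation}
\end{lemma}
{\it Proof.} Let $\lambda_0=\sqrt{z_0}$, and let $\phi\ne0$ solve $\phi'=L_f(\lambda_0)\phi$, with $\phi$ parallel to $e_1$ to the left of the support and to $e_2$ to the right. Put $d=\lambda_0|\phi_1|^2+\bar\lambda_0|\phi_2|^2$, which has positive real part, and
\[ D^0=\frac1{|d|}\begin{pmatrix}\bar d\lambda-r_0d\lambda^{-1}&-(z_0-\bar z_0)\phi_1\bar\phi_2\\-(z_0-\bar z_0)\bar\phi_1\phi_2&d\lambda-r_0\bar d\lambda^{-1}\end{pmatrix}.\]
Then $D^0(\lambda_0)\phi=0$, and $\det D^0-z-r_0^2/z$ is real and independent of $z$. So (\ref{dar}) holds.

Consider $L^0=(D^0_x+D^0L_f)(D^0)^{-1}$. At $\lambda_0$ the first factor annihilates $\phi$, which spans the range of the adjugate of $D^0$. Hence $L^0$ has no pole at $\lambda_0$, and by symmetry none at $-\lambda_0$ or $\pm\bar\lambda_0$. It is trace free, has the symmetries of $L_f$, and $L^0+ik\sigma_3=O(|\lambda|+|\lambda|^{-1})$. It is therefore of the form (\ref{lax}) for some $f^0=(u^0,v^0)$, but with an arbitrary real function $V^0$ in place of $V$. For large $|x|$ the matrix $D^0$ is constant and diagonal, so that $L^0=L_f$ there.

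We have $L^0-L_f=(D^0_x+[D^0,L_f])(D^0)^{-1}$. The function $V$ drops out of the first factor, because multiplying $\phi$ by $e^{i\alpha\sigma_3}$ conjugates $D^0$ by this matrix. Also, $D^0$ is a smooth function of $\lambda_0$ and of the point $[\phi]$ of the projective line, and equals $(\lambda-r_0/\lambda)I$ when $\gamma_0=0$. Reading off the Laurent coefficients on $|\lambda|=2\sqrt{r_0}$, we get
\[ |f^0-f|+|V^0-V|\le C(1+|f|),\]
where $C=O(\gamma_0)$ under the hypotheses of (\ref{close}). Set
\[ \alpha(x)=\int_0^x\Big(V^0-\tfrac14(|u^0|^2-|v^0|^2)\Big)dy,\qquad D=e^{i\alpha\sigma_3}D^0,\qquad f^\flat=e^{2i\alpha}f^0 .\]
Then $D_x=L_{f^\flat}D-DL_f$, and (\ref{close}) follows. Up to unimodular constants, $D_{11}$ equals $(z-z_0)/\lambda$ far to the left and $(z-\bar z_0)/\lambda$ far to the right. Thus $a_{f^\flat}$ is a unimodular multiple of $a_f(z-\bar z_0)/(z-z_0)$, which gives the assertions on $\n$ and $\nu$. $\Box$

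\begin{proposition}\label{rigid}
Let $f\in L^2$ be nonzero with $\nu_f=0$. Suppose that its parameters $z_j$ are finite in number or have the same modulus. Then $f$ is a multi-soliton with these parameters.
\end{proposition}
{\it Proof.} Put $f_m=f\one_{[-m,m]}$. By Proposition \ref{spec}(e) we can label zeros $z_{j,m}\in\C_+$ of $a_{f_m}$, counted with multiplicity, so that $z_{j,m}\to z_j$ for each $j$. This includes the negative $z_j$.

Suppose there are $n<\infty$ parameters. Removing the $z_{j,m}$ in turn by Lemma \ref{remove} gives functions $g_m$ with $Q(g_m)\to Q(f)-4\sum\gamma_j=0$. Let $D^{(m)}$ be the adjugate of the product of the $n$ Darboux matrices. It satisfies (\ref{dar}) for the $z_{j,m}$, and
\[ \partial_xD^{(m)}=L_{f_m}D^{(m)}-D^{(m)}L_{g_m}.\]
For real $\lambda$, (\ref{dar}) implies $D^*D=(\det D)I$. The coefficients of $D^{(m)}$ are therefore bounded, and along a subsequence they converge at $x=0$. Since $L_{f_m}\to L_f$ and $L_{g_m}\to L_0$ in $L^1_{loc}$, they converge for all $x$. The limit is the matrix required in Definition \ref{def}.

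Now let the family be infinite, and take $N$ so large that $\gamma_j<1$ for $j>N$. Remove from $f_m$ the zeros $z_{j,m}$ with $N<j\le N_m$, where $N_m\to\infty$ so slowly that $\sum_{j\le N_m}|z_{j,m}-z_j|\to0$. For the resulting functions $h_m$,
\[ \n_{h_m}\to\sum_{j\le N}\delta_{z_j}\ \text{ vaguely},\qquad\m_{h_m}\to4\sum_{j\le N}\gamma_j\delta_{z_j}\ \text{ narrowly}.\]
By Proposition \ref{spec}(d), a subsequence converges in $L^2_{loc}$ to some $h^N$. Apply Lemma \ref{split}(b) with $x^1_m=0$. Since $\m_g\ge4\theta\n_g\ge 0$ for every $g$, we obtain $\n_{h^N}\le\sum_{j\le N}\delta_{z_j}$ and $\nu_{h^N}=0$. So $h^N$ is zero or a multi-soliton with parameters among $z_1,\dots,z_N$. By (\ref{close}),
\[ \|h^N-f\|_{L^2(-R,R)}\le C_R\sum_{j>N}\gamma_j .\]
As $Q(h^N)\le Q(f)$, it follows that $h^N\to f$ in $L^2$. $\Box$

\begin{lemma}\label{one}
A $1$-soliton with parameter $z_1=re^{i\gamma}$ equals $e^{i\alpha_0}S_{z_1}(\cdot-x_0)$ for some real $\alpha_0,x_0$.
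\end{lemma}
{\it Proof.} Write $S=(u,v)$. The first column of $D$ has the form $(\alpha\lambda+\beta/\lambda,\ h)^T$. By (\ref{dar}), $|\alpha|=1$ and $\beta=-r\alpha e^{i\phi}$ with $\phi$ real, and $|h|^2=2r(\cos\phi-\cos\gamma)$. Comparing powers of $\lambda$ in $D_x=L_SD-DL_0$ gives
\[ h=\alpha\bar v=\beta\bar u,\quad\alpha'=-\tfrac i4|S|^2\alpha,\quad\beta'=\tfrac i4|S|^2\beta,\quad h'=iVh-\tfrac i2(\beta\bar v-\alpha\bar u).\]
Hence $\phi'=\frac12|S|^2=(r+r^{-1})(\cos\phi-\cos\gamma)$. Since $S\ne0$, the function $\phi$ increases from $-\gamma$ to $\gamma$ modulo $2\pi$. After a translation, $e^{i\phi}=\overline{U_\gamma(y)}/U_\gamma(y)$ with $y$ as in (\ref{sol}). The same equations give
\[ |v|^2=r|U_\gamma(y)|^2,\qquad(\arg v)'=-\tfrac12\phi'-\tfrac12(r-r^{-1})\cos\gamma,\qquad u=-r^{-1}e^{i\phi}v .\]
This is (\ref{sol}) up to a constant phase. $\Box$

\section{Transport of the charge}

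Let $\psi$ be a solution, and let $M(x,t)$ be the Jost matrix of $\psi(t)$.

\begin{lemma}\label{flow}
The function $a=a_{\psi(t)}$ and the measures $\m=\m_{\psi(t)}$, $\n=\n_{\psi(t)}$ do not depend on $t$. For all $x_0,x,t$ there is a matrix $\Phi$, analytic in $\lambda\in\C^*$, with determinant $1$ and even diagonal entries, lying in $SU(2)$ for $z>0$ and in $SU(1,1)$ for $z<0$, such that
\begin{equation}\label{Phi}
\Phi\,M(x_0,0)=M(x,t)\,e^{-i\vartheta\sigma_3},\qquad\vartheta=\tfrac14\big(z(x-x_0+t)-z^{-1}(x-x_0-t)\big).
\end{equation}
\end{lemma}
{\it Proof.} First let $\psi_0\in C_c^\infty$. In the variables $\xi=x+t$, $\eta=x-t$, a direct computation shows that (\ref{mtm}) makes the system
\[ \phi_\xi=G(\lambda,v)\phi,\quad\phi_\eta=-G(\lambda^{-1},u)\phi,\qquad G(\lambda,v)=-\frac i4(\lambda^2-|v|^2)\sigma_3-\frac{i\lambda}2\begin{pmatrix}0&v\\\bar v&0\end{pmatrix},\]
compatible. The sum of its two equations is $\phi_x=L_\psi\phi$. Let $\Phi$ be its fundamental matrix from $(x_0,0)$ to $(x,t)$. The solution equal to $e^{-i\vartheta}e_1$ to the left of the support of $\psi$ is $e^{-i\vartheta}\mu_1$, and the one equal to $e^{i\vartheta}e_2$ to the right is $e^{i\vartheta}\mu_2$. This proves (\ref{Phi}), and taking determinants shows that $a$ is conserved.

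The differential of $\int_{-\infty}^x|\psi|^2$ is $|v|^2d\xi+|u|^2d\eta$. So the integral of $|v|^2$ along a line $\eta=$ const and that of $|u|^2$ along a line $\xi=$ const are at most $Q(\psi_0)$. Join $(x_0,0)$ to $(x,t)$ by two characteristic segments. Gronwall's inequality bounds $\Phi$, locally uniformly in $\lambda\in\C^*$, in terms of $Q(\psi_0)$ and the endpoints. The general case follows by approximation, Montel's theorem and Proposition \ref{spec}(e). $\Box$

\medskip
By Proposition \ref{spec}(d), the translates of the functions $\psi(t)$ form a precompact set in $L^2_{loc}$. We also note that
\begin{equation}\label{im}
\Im\vartheta=\Im k\,\big(x-x_0-c(z)t\big).
\end{equation}

\begin{lemma}\label{prop}
Let $t_n\to+\infty$ and $x_n/t_n\to c\in[-\infty,\infty]$. Suppose that the measures $\m$ of $\psi(t_n)\one_{x<x_n}$ and of $\psi(t_n)\one_{x>x_n}$ converge vaguely to $\m_-$ and $\m_+$. Then
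\[ \m_-\ge\m\ \text{ on }\{c(z)<c\},\qquad\m_+\ge\m\ \text{ on }\{c(z)>c\}.\]
\end{lemma}
{\it Proof.} By continuous dependence and Proposition \ref{spec}(e), we may replace $\psi$ at the $n$th stage by a solution $\psi^n$ with $C_c^\infty$ data, so that $\psi^n(0)\to\psi_0$ and $\m_\pm$ are unchanged. Fix $x_0$. Let $a^n_\pm,b^n_\pm$ be the entries of the Jost matrix of $\psi^n$ at $(x_n,t_n)$, and $\hat a^n_\pm,\hat b^n_\pm$ those at $(x_0,0)$. Let $a^n$ be their common determinant. By (\ref{Phi}),
\[ g_n:=a^n\,\Phi_{11}e^{i\vartheta}=a^n_-\hat a^n_+-e^{2i\vartheta}b^n_+\hat b^n_- .\]
Put $h_n=a^n_-\hat a^n_+$, and let $\Omega$ be a half-annulus on whose closure $c(z)<c$. By (\ref{im}), $|e^{2i\vartheta}|\le1$ in $\Omega$ for large $n$, and $e^{2i\vartheta}\to0$ locally uniformly there. Along a subsequence, $g_n$ and $h_n$ thus have the same nonzero limit. Proposition \ref{spec} gives the harmonic majorants and the bound on the number of zeros of $h_n$ in $\Omega_-$.

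On $\R_-$ we have $|\Phi_{11}|\ge1$, and $w=\Phi_{21}/\Phi_{11}$ satisfies $|w|<1$. Again by (\ref{Phi}),
\[ \hat a^n_+=\det\big(\Phi e_1,\Phi\mu_2(x_0,0)\big)=e^{i\vartheta}\Phi_{11}\,a^n_+(1-ww^n_+).\]
Together with (\ref{neg}) this gives
\[ \frac{g_n}{h_n}=\frac{1-w^n_-w^n_+}{1-ww^n_+}\qquad\text{on }\R_- ,\]
which is never negative. By Lemma \ref{comp}(2), $\m[g_n]-\m[h_n]\to0$ on test functions supported in the annulus.

Now $|\Phi_{11}e^{i\vartheta}|$ is at most $1$ on $\R_+$ and at least $1$ on $\R_-$. Hence $\m[\Phi_{11}e^{i\vartheta}]\ge0$, that is, $\m[g_n]\ge\m[a^n]$. In the limit,
\[ \m_-+\m_{\psi_0\one_{x>x_0}}\ge\m\qquad\text{on }\{c(z)<c\}.\]
The mass of the second term tends to zero as $x_0\to+\infty$, which proves the first inequality. The second follows in the same way from
\[ a^n\,\Phi_{22}e^{-i\vartheta}=a^n_+\hat a^n_--e^{-2i\vartheta}b^n_-\hat b^n_+ ,\]
with $x_0\to-\infty$. $\Box$

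\medskip
The charges on the two sides of $x_n$ add up to $\m(X)$. So if $c\in\R$ and $\m\{c(z)=c\}=0$, the lemma implies
\begin{equation}\label{side}
\m_{\psi(t)\one_{\pm(x-ct)>0}}\to\one_{\pm(c(z)-c)>0}\,\m\quad\text{narrowly as }t\to+\infty .
\end{equation}

\begin{proposition}\label{profile}
Let $t_n\to+\infty$ and $\psi(\cdot+x_n,t_n)\to S\ne0$ in $L^2_{loc}$. Then $\nu_S=0$, the zeros of $a_S$ in $\C_+$ are simple, and $x_n/t_n\to c(z_j)$ for every parameter $z_j$ of $S$. In particular, $S$ is a multi-soliton.
\end{proposition}
{\it Proof.} It suffices to argue along subsequences, so we assume $x_n/t_n\to c\in[-\infty,\infty]$.

{\it Step 1: localization.} Cut $\psi(t_n)$ at $x_n\pm R_n$ as in Lemma \ref{split}, with $R_n=o(t_n)$. Along a subsequence we get $\m=\m_-+\m_S+\m_+$, where $\m_\mp$ are the limits for the left and right pieces. By Lemma \ref{prop}, $\m_S$ is carried by $\{c(z)=c\}$. Since $S\ne0$, we have $|c|<1$, and this set is the semicircle $|z|=\delta$ with $\delta^2=(1-c)/(1+c)$. It remains to exclude multiple zeros of $a_S$ and atoms of $\nu_S$ at $\pm\delta$.

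We use the following classical fact \cite[Theorems 9 and 10]{dB}. If a nonzero analytic function $F$ in $\C_+$ is a quotient of bounded analytic functions, then the coefficient of $\Im z$ in the Nevanlinna representation of $\log|F|$ equals $\limsup_{y\to\infty}y^{-1}\log|F(iy)|$. After a M\"obius transformation, (\ref{rep}) gives
\begin{equation}\label{type}
\limsup_{y\downarrow0}\,y\log|a_f(s+iy)|=-\frac s2\,\nu_f(\{s\}),\qquad f\in L^2,\ s\in\R\setminus\{0\}.
\end{equation}

{\it Step 2: the point $-\delta$.} Let $\mu_j^S$ be the Jost solutions of $S$. Their values at $0$ are obtained from $\mu^S_1(-R)$ and $\mu^S_2(R)$ by matrices analytic in $\lambda\in\C^*$. Proposition \ref{spec}(b) for the two tails of $S$ gives, near $-\delta$,
\[ \log|a_S|\le C_R+\frac14\tan\frac\theta2\int_{|x|>R}|S|^2 .\]
By (\ref{type}), $\nu_S(\{-\delta\})\le\int_{|x|>R}|S|^2$ for every $R$. So this atom vanishes.

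{\it Step 3: a Wronskian identity.} Along a subsequence, $\mu_j(x_n+x,t_n)$ converges locally uniformly in $(x,z)$. The limit is a bounded solution of the Jost equation of $S$, so it equals $A_j(z)\mu_j^S(x)$ with $A_j$ analytic. Letting $x\to\mp\infty$ in Proposition \ref{spec}(b) shows that $A_1,A_2$ are bounded for $0<\theta<\pi/2$. Taking determinants,
\begin{equation}\label{fact}
a=A_1A_2\,a_S .
\end{equation}

Let $\mu_j^0=\mu_j(0,0)$, and let $\Phi_n,\vartheta_n$ be as in (\ref{Phi}) for $x_0=0$ and the point $(x_n,t_n)$. Fix $\mathbf e\in\C^2$ and a linear functional $P$ on $\C^2$. By Cramer's rule, $a\,\mathbf e=\beta_1\mu_1^0+\beta_2\mu_2^0$ with $\beta_1=\det(\mathbf e,\mu_2^0)$ and $\beta_2=\det(\mu_1^0,\mathbf e)$. Applying $P\Phi_n$ we get
\[ aE_n=m_1e^{-i\vartheta_n}+m_2e^{i\vartheta_n},\qquad E_n=P\Phi_n\mathbf e,\quad m_j=\beta_j\,P\mu_j(x_n,t_n).\]
Put $y_n=m_1e^{-i\vartheta_n}$. With primes now denoting $z$-derivatives,
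\begin{equation}\label{W}
W_n:=y_n(aE_n)'-y_n'\,aE_n=2i\vartheta_n'm_1m_2+m_1m_2'-m_1'm_2 .
\end{equation}
The first expression shows that $W_n$ inherits the vanishing of $a$, up to one derivative. The second shows that, locally uniformly in $\C_+$,
\begin{equation}\label{Wlim}
\frac{W_n}{t_n}\to W=\frac i2(1+c)\Big(1-\frac{\delta^2}{z^2}\Big)A_1A_2F,\qquad F=\beta_1\beta_2\,P\mu_1^S(0)\,P\mu_2^S(0).
\end{equation}

Let $z_0\in\C_+$ be a zero of $a$ of order $m$. Each $W_n$, and hence $W$, vanishes there to order at least $m-1$. Jost solutions are nonzero vectors, so we can choose $\mathbf e$ and $P$ with $F(z_0)\ne0$. Then $A_1A_2$ vanishes to order at least $m-1$. By (\ref{fact}), $a_S$ has at most a simple zero at $z_0$.

{\it Step 4: the point $\delta$.} We repeat the last argument with an exponential order of vanishing. The variable $\zeta=i/(z-\delta)$ maps the disc $\mathcal D=\{|z-\delta-i\delta/4|<\delta/4\}$ onto $\Re\zeta>2/\delta$. For $g$ analytic in $\mathcal D$ with $|g|\le C|\zeta|^2$, put
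\[ \tau(g)=-\limsup_{y\downarrow0}\,y\log|g(\delta+iy)|\in[0,\infty].\]
Clearly $\tau(g+h)\ge\min(\tau(g),\tau(h))$. The Nevanlinna representation of the bounded function $g/\zeta^2$, with the fact recalled in Step 1, shows that $\tau$ is additive under products of bounded functions and that
\begin{equation}\label{PL}
|g|\le C|\zeta|^2e^{-\tau(g)(\Re\zeta-2/\delta)}
\end{equation}
with the same constant $C$. By (\ref{type}), $\tau(a_f)=\frac\delta2\nu_f(\{\delta\})$.

For any $f\in L^2$, the components of $\mu_1(0)$ cannot both have $\tau\ge\eps>0$. Otherwise $\tau(a_-(x))\ge\eps$ for every $x$, because the transfer matrix from $0$ to $x$ is analytic at $\delta$. But $\tau(a_-(x))\le\frac\delta2\int_{-\infty}^x|f|^2$, which tends to zero as $x\to-\infty$. The same holds for $\mu_2$. So for each of the four factors of $F$, the choices of $\mathbf e$ or $P$ that give $\tau>0$ form a proper subspace. We fix $\mathbf e$ and $P$ with $\tau(F)=0$.

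The $m_j$ are bounded for $0<\theta<\pi/2$, uniformly in $n$. Hence $|m_j'|\le C/\Im z\le C|\zeta|^2$ in $\mathcal D$, and the second expression in (\ref{W}) gives $|W_n|\le Ct_n|\zeta|^2$ with $C$ independent of $n$. On the other hand, (\ref{PL}) for $a$ and Cauchy's estimate in the variable $\zeta$ give $\tau(a')\ge\tau(a)$. For fixed $n$, the functions $E_n$ and $\vartheta_n$ are analytic at $\delta$. The first expression in (\ref{W}) therefore gives $\tau(W_n)\ge\tau(a)$. By (\ref{PL}),
\[ |W_n|/t_n\le C|\zeta|^2e^{-\tau(a)(\Re\zeta-2/\delta)}\]
uniformly in $n$, so $\tau(W)\ge\tau(a)$. By (\ref{Wlim}), $\tau(A_1A_2)\ge\tau(a)$, and (\ref{fact}) forces $\tau(a_S)=0$. Thus $\nu_S(\{\delta\})=0$, and so $\nu_S=0$. The last assertion follows from Proposition \ref{rigid}. $\Box$

\section{Proof of the main results}

Let $(z_j)_{j\in J}$ and $\nu$ be the data assigned to $\psi_0$ by Proposition \ref{spec}. Fix a sequence $\chi_m$ dense in the unit ball of $C_c(X)$ and put
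\[ \operatorname{dist}(\mu,\mu')=\sum_{m\ge1}2^{-m}\Big|\int\chi_m\,d(\mu-\mu')\Big| .\]
This metrizes vague convergence on bounded sets and is dominated by the total variation. Fix also a dense sequence $c_m$ in $\R$ with $\m\{c(z)=c_m\}=0$. For $\rho\in L^2$ and $t>0$ let
\[ \rho^{m,\pm}=\one_{\pm(x-c_mt)>0}\,\rho,\qquad\nu^{m,\pm}=\one_{\pm(c(s)-c_m)>0}\,\nu,\]
and
\[ \mathcal E(\rho,t)=\|\rho\|_*+|Q(\rho)-\nu(\R)|+\operatorname{dist}(\s_\rho,\nu)+\sum_{m,\pm}2^{-m}\operatorname{dist}(\s_{\rho^{m,\pm}},\nu^{m,\pm}).\]

If $\mathcal E(\rho_n,t_n)\to0$, then (iii) of Theorem \ref{T1} holds. Indeed, the total masses converge, so the vague convergences are narrow. Therefore
\[ \big(\one_{x<c_mt_n}-\one_{c(Z)<c_m}\big)\rho_n=\one_{c(Z)\ge c_m}\rho_n^{m,-}-\one_{c(Z)<c_m}\rho_n^{m,+}\to0\quad\text{in }L^2 .\]
In particular the part of $\rho_n$ in $|x|>2t_n$ tends to zero. On $[-2,2]$ a continuous $\varphi$ is a uniform limit of step functions with jumps among the $c_m$, and (iii) follows.

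\begin{lemma}\label{rem}
There is a function $\varpi$, depending only on $\psi_0$, with $\varpi(\eps)\to\varpi(0)=0$ as $\eps\to0$, which has the following property. Let $t_n\to+\infty$ and $\psi(\cdot+x_n^l,t_n)\to S^l\ne0$ in $L^2_{loc}$ for $1\le l\le N$, where $|x_n^l-x_n^{l'}|\to\infty$ for $l\ne l'$. Put
\[ \rho^N_n=\psi(t_n)-\sum_{l\le N}S^l(\cdot-x_n^l),\qquad\eps=4\sum_{j\in J}\gamma_j-\sum_{l\le N}Q(S^l).\]
Then $\sum_l\n_{S^l}\le\n$, $\eps\ge0$, and $\limsup_n\mathcal E(\rho^N_n,t_n)\le\varpi(\eps)$.
\end{lemma}
{\it Proof.} Lemma \ref{split}(b), with $R_n=o(t_n)$, gives $g_n=\rho_n^N+o(1)$ in $L^2$ such that
\begin{equation}\label{rest}
\n_{g_n}\to\n-\sum_{l\le N}\n_{S^l},\qquad\m_{g_n}\to\m-\sum_{l\le N}\m_{S^l},\qquad Q(g_n)\to\nu(\R)+\eps .
\end{equation}
The first limit is nonnegative, and $\nu_{S^l}=0$ by Proposition \ref{profile}. So $\eps\ge0$, and the second limit differs from $\nu$ by a positive measure of mass $\eps$.

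Next, $\limsup_n\|\rho_n^N\|_*^2\le\eps$. Otherwise, by precompactness, a subsequence would have one more local limit, of charge greater than $\eps$. Its centres would diverge from the $x_n^l$, because $\rho_n^N(\cdot+x_n^l)\to0$ in $L^2_{loc}$. This contradicts the previous paragraph applied to $N+1$ limits.

By Lemma \ref{split}(c), $\operatorname{dist}(\m_g,\s_g)\to0$ as $\|g\|_*\to0$, uniformly for $Q(g)\le Q(\psi_0)$. Also $g\mapsto\s_g$ is Lipschitz from bounded sets of $L^2$ to the total variation norm. This controls the first three terms of $\mathcal E$.

For the remaining terms, note that $x_n^l/t_n$ converges to a number $c(z_j)$, which is different from every $c_m$. The local limit of $\psi(t_n)\one_{\pm(x-c_mt_n)>0}$ at $x_n^l$ is thus $S^l$ or $0$, according to the side of $c_m$ on which this number lies. By Lemma \ref{split}(b) and (\ref{side}), the measure $\m$ of $g_n^{m,\pm}$ tends to a measure within $\eps$ of $\nu^{m,\pm}$. We conclude as before, uniformly in $m$. $\Box$

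\medskip\noindent
{\it Proof of Theorem \ref{T1}.} We choose the $S^l$ inductively. Suppose that $S^1,\dots,S^N$ have been found, and put $\eta_N=\limsup_n\|\rho_n^N\|_*$. If $\eta_N=0$ we stop. Otherwise we pass to a subsequence and choose $x_n^{N+1}$ so that $\rho_n^N$ has norm at least $\eta_N/2$ on $(x_n^{N+1},x_n^{N+1}+1)$. These points diverge from the earlier ones. Along a further subsequence, $\psi(\cdot+x_n^{N+1},t_n)$ has a local limit $S^{N+1}$ with $Q(S^{N+1})\ge\eta_N^2/4$. If the process does not stop, we take a diagonal subsequence. In that case $\eta_N\to0$, since $\sum_lQ(S^l)\le Q(\psi_0)$.

Once $\eta_N<\eps_0$, Proposition \ref{spec}(c) and (\ref{rest}) show that $\n-\sum_{l\le N}\n_{S^l}$ is carried by $\{\theta\le\arcsin(\eta_N/\eps_0)\}$. Hence
\[ \n=\sum_l\n_{S^l}.\]
This defines the partition of $J$, and Proposition \ref{profile} gives (i) and (ii). It also shows that the number $\eps$ in Lemma \ref{rem} is zero at the last step, or tends to zero as $N\to\infty$. If $N_n$ tends slowly enough to the number of classes, then $\rho_n=\rho_n^{N_n}$ satisfies $\mathcal E(\rho_n,t_n)\to0$. This proves (iii). $\Box$

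\medskip\noindent
{\it Proof of Theorem \ref{T2}.} By (i), (ii) and the hypothesis, every class in Theorem \ref{T1} has one element, so Lemma \ref{one} applies. For fixed $N$, with indices at most $\min(N,\#J)$, consider
\[ \sum_j\Big(\|\psi(\cdot+x_j,t)-e^{i\alpha_j}S_{z_j}\|_{L^2(-N,N)}+\Big|\frac{x_j}t-c(z_j)\Big|\Big)+\sum_{j\ne j'}\frac1{|x_j-x_{j'}|}.\]
By the preceding proof, every sequence of times tending to $+\infty$ has a subsequence along which the infimum over $(x_j,\alpha_j)$ tends to zero. So the infimum tends to zero as $t\to+\infty$.

Let $N$ grow slowly with $t$ and choose near-minimizers. We obtain functions $x_j(t)$ with the stated properties and functions $\alpha_j(t)$ such that
\[ e^{-i\alpha_j(t)}\psi(\cdot+x_j(t),t)\to S_{z_j}\quad\text{in }L^2_{loc}\]
for each $j$. Let $\rho^N(t)$ be the remainder after subtracting the first $N$ modulated solitons. Lemma \ref{rem} applies along any sequence of times on which the phases converge. It gives
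\[ \limsup_{t\to+\infty}\mathcal E(\rho^N(t),t)\le\varpi\Big(4\sum_{j>N}\gamma_j\Big).\]
It remains to let $N(t)\to\#J$ slowly enough. $\Box$

\medskip\noindent
{\it Proof of Theorem \ref{T3}.} Taking total masses in (\ref{side}), we find that $\int_{x<ct}|\psi|^2dx\to\m\{c(z)<c\}$ for all but countably many $c$. This is the first assertion. If the charge in $(a,b)$ does not tend to zero, then some sequence $\psi(t_n)$ has a nonzero local limit. By Proposition \ref{profile} with $x_n=0$ and Lemma \ref{rem}, some $z_j$ has $c(z_j)=0$, that is, $|z_j|=1$. If $J$ is empty, Theorem \ref{T1} gives $\|\psi(t)\|_*\to0$. If $J$ is not empty, its proof produces a nonzero local limit of translates of $\psi(t_n)$, so $\|\psi(t)\|_*$ does not tend to zero. $\Box$

\end{document}
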